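\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cstar}{\ensuremath{\mathrm{C}^{*}}}
\newcommand{\Cr}{\mathrm{C}^{*}_{r}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gh}{\widehat{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{Coboundaries and finiteness for groupoid \cstar-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

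\begin{abstract}
We characterize finiteness of the \cstar-algebra of an ample groupoid in dynamical terms,
with no minimality assumption. If the groupoid is inner exact and its closed invariant
reductions satisfy the Baum--Connes conjecture, then its reduced \cstar-algebra is stably
finite exactly when no non-zero positive function on the unit space is a coboundary. For
amenable groupoids the same condition characterizes quasidiagonality and embeddability
into an AF algebra. Both results rest on an index theorem for invariant measures which
allows arbitrary isotropy.
\end{abstract}

\maketitle

\section{Introduction}

Ample groupoids give a common description of Cantor dynamical systems, graphs and
higher-rank graphs, tilings and inverse semigroups. One of the first questions about the
\cstar-algebra of such an object is whether it is finite, and the question has three
standard meanings. The algebra may be stably finite, it may be quasidiagonal, or it may
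embed into an AF algebra. Each of these properties follows from the next, and Blackadar
and Kirchberg~\cite{BK} asked whether they coincide for separable nuclear
\cstar-algebras. For an algebra built from dynamics one also wants to read the answer from
the dynamics.

The model is Pimsner's theorem~\cite{Pi}: for a crossed product $C(X)\rtimes\Z$, all three
properties are equivalent to chain recurrence. Brown~\cite{Br} proved an analogue for
crossed products of AF algebras by $\Z$, where the obstruction is a positive coboundary in
$\K_0$. Voiculescu~\cite[4.6]{Vo2} asked what happens for actions of $\Z^2$.

Much is now known in the presence of a faithful trace. Lin~\cite{Lin1} showed that
$C(X)\rtimes\Z^d$ embeds into a unital simple AF algebra exactly when there is an invariant
probability measure of full support. A separable nuclear \cstar-algebra with a faithful
trace which satisfies the Universal Coefficient Theorem (UCT) is quasidiagonal by the
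theorem of Tikuisis, White and Winter~\cite{TWW}, and AF-embeddable by that of
Schafhauser~\cite{Sc1}; see the survey~\cite{Sc2}. A recent preprint of Lin~\cite{Lin2}
removes the UCT from the first of these results for unital simple algebras. At the other
extreme, Gabe~\cite{Ga} settled the traceless case. Between the two, Brown and
Dadarlat~\cite{BD} and Moutzouris~\cite{Mo} treated certain extensions.

Rainone and Sims~\cite{RS} introduced the \emph{coboundary condition} for an ample groupoid
$G$. It says that no non-zero positive integer-valued function on the unit space is a sum
of differences $1_{s(E)}-1_{r(E)}$, where $E$ runs over compact open bisections. They
observed that the condition is necessary for stable finiteness of $\Cr(G)$. For minimal $G$
they proved that it is sufficient, and that it gives quasidiagonality if $G$ is also
amenable \cite[Theorem~6.5 and Corollary~6.6]{RS}; see also \cite{BL}, and \cite{CaHS} for
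cofinal higher-rank graphs. In those arguments minimality turns the coboundary condition
into a faithful trace. In general there is no such trace, as the shift on the one-point
compactification of $\Z$ shows.

We remove the minimality hypothesis. Theorem~\ref{thm:sf} shows that the coboundary
condition characterizes stable finiteness of $\Cr(G)$ whenever $G$ is inner exact and its
closed invariant reductions satisfy the Baum--Connes conjecture. This covers, for example,
all Cantor actions of hyperbolic groups. Theorem~\ref{thm:main} shows that for every
amenable ample groupoid, the coboundary condition, stable finiteness, quasidiagonality and
AF-embeddability are equivalent. Nothing is assumed about the isotropy or the ideal
structure. In particular, Pimsner's theorem for totally disconnected spaces extends from
$\Z$ to all countable amenable groups.

In place of a faithful trace, the coboundary condition provides a chain of open invariant
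sets with an invariant measure on each step. Two difficulties then arise. The first is that
coboundaries only see the unit space, whereas an infinite projection can be the index of
any class in $\K_1$ of a quotient. We prove that our measures vanish on all such indices
(Theorem~\ref{thm:index}). This is a relative of Atiyah's $L^2$-index theorem~\cite{At} and
of the work on gap labelling~\cite{BOO,KP}. Our proof uses a version of the algebras of
Kasparov and Skandalis~\cite{KS}, arranged as in the homological approach of Meyer and
Nest~\cite{MN}. Proietti and Yamashita~\cite{PY} have constructed a Chern character for
ample groupoids with torsion-free isotropy by other means.

The second difficulty is that the chain may have any order type. A single step can be
handled by combining Schafhauser's theorem with an extension argument that goes back to
Spielberg~\cite{Sp} and Brown and Dadarlat~\cite{BD}. The use of total orders on $\K_0$ is
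also found in~\cite{Sp}. To pass through infinitely many steps we use constructions in
which errors do not accumulate. These are in the spirit of the homotopy invariance theorems
of Voiculescu~\cite{Vo1} and Ozawa~\cite{Oz}, and they rely on the stable uniqueness theorem
of Dadarlat and Eilers~\cite{DE}.

We do not settle the Blackadar--Kirchberg problem for arbitrary nuclear \cstar-algebras,
and we do not treat unit spaces of positive dimension. We also do not know whether
Theorem~\ref{thm:sf} holds without its two hypotheses.

\medskip

Section~\ref{sec:prelim} fixes notation and states the results that we quote. In
Section~\ref{sec:levels} we build the chain of invariant sets, and in
Section~\ref{sec:index} we prove the index theorem. Sections~\ref{sec:sf}, \ref{sec:qd}
and~\ref{sec:af} deal in turn with stable finiteness, quasidiagonality and AF embeddings.
Section~\ref{sec:appl} applies the results to group actions and to higher-rank graphs.

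\section{Preliminaries and Notation}\label{sec:prelim}

We write $B^+$ for the \cstar-algebra $B$ with a new unit adjoined, $\mathbb{K}$ for the
compact operators, and $\mathcal{Q}$ for the universal UHF algebra. We call $B$
\emph{stably finite} if every isometry in every $M_n(B^+)$ is unitary. Unital completely
positive is abbreviated to ucp. General references are \cite{Bl,BO}.

\subsection{Groupoids.}
Throughout, $G$ is a second countable, locally compact, Hausdorff, ample groupoid with unit
space $X$, and $G^x=r^{-1}(x)$. The compactly supported locally constant functions on $G$
form a dense $*$-subalgebra $\mathbb{C}[G]$ of $\Cr(G)$. Restriction to $X$ extends to a
faithful conditional expectation $\mathbb{E}$. An open invariant set $U\subseteq X$ gives an
ideal $I_U=\Cr(G|_U)$. We call $G$ \emph{inner exact} if
\begin{equation}\label{eq:exact}
0\longrightarrow I_U\longrightarrow \Cr(G)\longrightarrow \Cr(G|_{X\setminus U})
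\longrightarrow 0
\end{equation}
is exact for all such $U$. In that case $a\in I_U$ if and only if $\mathbb{E}(a^*a)$
vanishes off $U$.

\begin{definition}[\cite{RS}]
Let $H_G\subseteq C_c(X,\Z)$ be the subgroup generated by the functions
$1_{s(E)}-1_{r(E)}$, for compact open bisections $E$. The groupoid $G$ satisfies the
\emph{coboundary condition} if $H_G\cap C_c(X,\Z)^+=\{0\}$.
\end{definition}

The group $C_c(X,\Z)/H_G$ is the Grothendieck group of the type semigroup $S(G)$
of~\cite{RS}. So the condition says that $x+y=y$ in $S(G)$ implies $x=0$.

\subsection{Traces.}
An \emph{invariant functional} is an additive map $\lambda:C_c(X,\Z)\to\mathbb{R}$ which
vanishes on $H_G$. No positivity or continuity is required. Extending $\lambda$ linearly,
we obtain a trace $f\mapsto\lambda(f|_X)$ on $\mathbb{C}[G]$. Suppose that $\lambda$ is
positive on $C_c(U,\Z)^+$ for an open invariant set $U$. Then it is given there by an
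invariant Radon measure $\mu$, and we say that $\lambda$ \emph{restricts to $\mu$ on $U$}.
The formula $\tau_\mu(a)=\int\mathbb{E}(a)\,d\mu$ defines a densely finite lower
semicontinuous trace on $I_U$. We also write $\tau_\mu$ for the induced map
$\K_0(I_U)\to\mathbb{R}$.

\subsection{Quoted results.}
Amenability passes to reductions to locally closed invariant sets. It implies that $G$ is
inner exact and that $\Cr(G)$ is nuclear~\cite{ADR}.

\begin{theorem}[\cite{Tu}]\label{thm:Tu}
If $G$ is amenable, then its Baum--Connes assembly map is an isomorphism and $\Cr(G)$
satisfies the UCT.
\end{theorem}

\begin{theorem}[{\cite[Theorem~A]{Sc1}}]\label{thm:Sch}
A unital separable nuclear \cstar-algebra which satisfies the UCT and has a faithful tracial
state admits a unital trace-preserving embedding into a simple AF algebra with a unique
tracial state.
\end{theorem}

A representation is \emph{essential} if its range contains no non-zero compact operator.

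\begin{theorem}\label{thm:abs}
Let $B$ be separable and nuclear, and let $D$ be unital. Let $\rho$ be a faithful essential
unital representation of $B^+$ on a separable Hilbert space $\Hs$.
\begin{enumerate}[(i)]
\item \textup{(Kasparov \cite{Ka}; see \cite[15.12]{Bl})} If an extension of $B$ by
$D\otimes\mathbb{K}$ has zero class in $\KK^1(B,D)$, then its sum with $1\otimes\rho$ is
conjugate to $1\otimes\rho$, modulo $D\otimes\mathbb{K}$, by a unitary multiplier.
\item \textup{(Dadarlat--Eilers \cite[Section~3]{DE})} If unital $*$-homomorphisms
$\phi,\psi:B^+\to D$ define the same class in $\KK(B,D)$, then $\phi\oplus(1\otimes\rho)$
and $\psi\oplus(1\otimes\rho)$ are approximately unitarily equivalent by unitaries in
$1+D\otimes\mathbb{K}(\mathbb{C}\oplus\Hs)$.
\end{enumerate}
\end{theorem}

We use two consequences of Voiculescu's theorem for a faithful essential unital
representation $\rho$ of a separable algebra. Every unital representation on a separable
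space can be approximately intertwined with $\rho$ by isometries. If the algebra is
quasidiagonal, then there are finite-rank projections which increase to $1$ and
asymptotically commute with $\rho$.

\section{A chain of invariant sets}\label{sec:levels}

For a minimal groupoid the coboundary condition yields an invariant measure of full
support. In general it yields a hierarchy of measures, each infinitesimal with respect to
those above it. In a totally ordered set, a \emph{jump} is a pair $(a^-,a)$ with $a^-<a$ and
no element strictly between the two.

\begin{proposition}\label{prop:chain}
Suppose that $G$ satisfies the coboundary condition. Then there is a family $\mathcal{U}$ of
open invariant subsets of $X$ with the following properties.
\begin{enumerate}[(i)]
\item $\mathcal{U}$ is totally ordered by inclusion, contains $\emptyset$ and $X$, and is
closed under unions and under interiors of intersections.
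\item For each jump $(U^-,U)$ of $\mathcal{U}$ there is an invariant functional on $X$ which
restricts on $U$ to a measure $\mu$ whose open null sets are exactly the open subsets of
$U^-$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $V=(C_c(X,\Z)/H_G)\otimes\mathbb{Q}$, and write $[K]\in V$ for the class of $1_K$. By
the coboundary condition, the positive functions define a partial order on $V$ in which
$[K]>0$ for each non-empty compact open $K$. Use Zorn's lemma to extend this to a total
order of the rational vector space $V$.

For a convex subgroup $C\subseteq V$, let $U_C$ be the union of the compact open sets $K$
with $[K]\in C$. This set is open and invariant. By compactness and convexity, a compact
open set $K$ lies in $U_C$ if and only if $[K]\in C$. The convex subgroups form a chain
which is closed under unions and intersections. So the family $\mathcal{U}$ of all sets
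$U_C$ satisfies~(i).

Given a jump $(U^-,U)$, choose a compact open $K\subseteq U$ with $K\not\subseteq U^-$, and
put
\[
C=\{v: |v|\le n[K]\text{ for some }n\},\qquad C^-=\{v: n|v|<[K]\text{ for all }n\}.
\]
A convex subgroup contains $C$ if it contains $[K]$, and otherwise it lies in $C^-$. Hence
$U^-\subseteq U_{C^-}\subsetneq U_C\subseteq U$, so $U^-=U_{C^-}$ and $U=U_C$. The map
$v\mapsto\sup\{t\in\mathbb{Q}:t[K]\le v\}$ from $C$ to $\mathbb{R}$ is positive and
$\mathbb{Q}$-linear, with kernel $C^-$. Any $\mathbb{Q}$-linear extension to $V$ gives the
functional in~(ii).
\end{proof}

\section{An index theorem}\label{sec:index}

Fix an open invariant set $U$ for which \eqref{eq:exact} is exact. Put $Y=X\setminus U$, and
let $\partial:\K_1(\Cr(G|_Y))\to\K_0(I_U)$ be the index map. We want to show that
$\tau_\mu\circ\partial=0$ when $\mu$ is the restriction of an invariant functional
$\lambda$. The obstacle is that $\lambda$ gives a trace only on $\mathbb{C}[G]$, not on
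$\Cr(G)$. We therefore represent K-theory classes by families of elements of
finite-dimensional algebras, to which $\lambda$ can be applied.

\subsection{Proper approximations.}
Let $W$ be the set of non-empty finite subsets of the fibres $G^x$, and let $p:W\to X$ be
the obvious map. A basic open set in $W$ has the form $\{\{xE_1,\dots,xE_m\}:x\in K\}$,
where the $E_i$ are disjoint compact open bisections with range $K$. Then $W$ is second
countable, locally compact and Hausdorff, and $p$ is a surjective local homeomorphism. The
groupoid $G$ acts on $W$ by left translation. The action is proper, because $w=gw'$ forces
$g\in ww'^{-1}$.

Fix an odd integer $k=2m+1\ge3$, and let $p:W^k\to X$ be the $k$-fold fibre product. Form
the ample groupoid
\[
\Gh=\{(w,g,w')\in W^k\times G\times W^k: p(w)=r(g),\ p(w')=s(g)\}
\]
with unit space $W^k$. For $J\subseteq\{1,\dots,k\}$ it has the open subgroupoid
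\[
\Gh^J=\{(w,g,w'): w_j=gw'_j\text{ for all }j\in J\}.
\]

If $J\ne\emptyset$ then $\Gh^J$ is proper, and \emph{every finite subset of
$\mathbb{C}[\Gh^J]$ lies in a finite-dimensional $*$-subalgebra}. Indeed, such a subset is
supported in the reduction to a compact open set of units, which is a compact groupoid. The
regular representations embed the algebra of that groupoid into the matrices over the
locally constant functions on its unit space.

For $S\in\{U,X,Y\}$, let $B_S$ and $B_S^J\subseteq B_S$ be the reduced \cstar-algebras of
the reductions of $\Gh$ and $\Gh^J$ to $p^{-1}(S)$. The section
$x\mapsto(\{x\},\dots,\{x\})$ of $p$ identifies $\Cr(G|_S)$ with a full corner of $B_S$. We
use it to identify their K-groups.

For $t\in[0,1)^k$ put $J(t)=\{j:t_j=0\}$. The set $L=\{t:J(t)\neq\emptyset\}$ is a union of
$k$ faces and is homeomorphic to $\mathbb{R}^{2m}$. Let $\beta$ generate $\K_0(C_0(L))$.
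Define
\[
R_S=\{f\in C_0(L,B_S): f(t)\in B_S^{J(t)}\text{ for all }t\},
\]
and let $\iota:R_S\to C_0(L,B_S)$ be the inclusion. The sequence
$0\to R_U\to R_X\to R_Y\to0$ is exact. This holds at each $t\in L$ because proper groupoids
are inner exact, and it follows globally by a partition of unity.

\begin{lemma}\label{lem:lift}
Suppose that $u\in\K_1(\Cr(G|_Y))$ lies in the range of the Baum--Connes assembly map for
$G|_Y$. If $k$ is large enough, then $\beta\times u\in\iota_*(\K_1(R_Y))$.
\end{lemma}

\begin{proof}
We may assume that $Y=X$. Define $\widetilde R$ in the same way as $R_X$, with $[0,1)^k$ in
place of $L$. The extension
\[
0\longrightarrow C_0((0,1)^k,B_X)\longrightarrow\widetilde R\longrightarrow R_X
\longrightarrow0
\]
maps into the corresponding extension with contractible middle term $C_0([0,1)^k,B_X)$. So
its boundary map is $\iota_*$ followed by an isomorphism. It is therefore enough to show
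that $u$ is killed by the map
\begin{equation}\label{eq:kill}
\K_1(\Cr(G))\cong\K_0\big(C_0((0,1)^k,B_X)\big)\longrightarrow\K_0(\widetilde R).
\end{equation}

We use Le Gall's equivariant KK-theory~\cite{LG}, with all tensor products of $G$-algebras
taken over $X$. The fibres of $p$ define a full $G$-equivariant Hilbert $C_0(X)$-module
$\ell^2(W)$. Its algebra $\mathcal{K}$ of compact operators contains $C_0(W)$ as the
diagonal. Put
\[
M=\{f\in C_0([0,1),\mathcal{K}): f(0)\in C_0(W)\}.
\]
Let $\eta\in\KK^G_1(C_0(X),M)$ be the Morita equivalence from $C_0(X)$ to $\mathcal{K}$,
followed by the inclusion $C_0((0,1),\mathcal{K})\subseteq M$. We have
$\mathcal{K}^{\otimes k}\rtimes_rG=B_X$. Replacing $\mathcal{K}$ by $C_0(W)$ in the places
$j\in J$ gives the subalgebra $B_X^J$. Hence $M^{\otimes k}\rtimes_rG=\widetilde R$, and up
to sign \eqref{eq:kill} is the descent of $\eta^{\otimes k}$.

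By hypothesis there are a proper $G$-compact space $Z$ and a class
$z\in\KK_1^G(C_0(Z),C_0(X))$ whose descent maps some element of $\K_0(C_0(Z)\rtimes_rG)$ to
$u$. The exterior product is graded commutative, so
\[
\eta^{\otimes k}\circ z=\pm(z\otimes1_{M^{\otimes k}})\circ(1_{C_0(Z)}\otimes\eta^{\otimes k}).
\]
It now suffices to prove that the descent of $1_{C_0(Z)}\otimes\eta^{\otimes k}$ is zero on
K-theory.

Choose $c\in C_c(Z,[0,1])$ which takes the value $1$ on every orbit. For $y\in Z$ lying over
$x\in X$, consider the function $g\mapsto c(g^{-1}y)$ on $G^x$. By properness its support
has at most $n$ points, for some $n$ independent of $y$. Let $k>n$, and choose distinct
numbers $s_1,\dots,s_k\in(0,1)$. Let $Z_j$ be the set of those $y$ for which this function
omits the value $s_j$. The sets $Z_j$ are invariant and cover $Z$. By properness they are
open, and
\[
\varphi_j(y)=\{g\in G^x: c(g^{-1}y)>s_j\}
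\]
defines a continuous equivariant map $Z_j\to W$ over $X$.

Put $O_j=Z_1\cup\dots\cup Z_j$ and $T_j=O_j\setminus O_{j-1}$. Over $T_j$, the map
$\varphi_j$ gives an invariant unit section of $\ell^2(W)$. So the Morita equivalence from
$C_0(T_j)$ to $C_0(T_j)\otimes\mathcal{K}$ is represented by an equivariant
$*$-homomorphism with range in $C_0(T_j)\otimes C_0(W)$. The inclusion
$C_0((0,1),C_0(W))\subseteq M$ factors through the contractible $G$-algebra
$C_0([0,1),C_0(W))$. Therefore $1_{C_0(T_j)}\otimes\eta=0$.

Reduced crossed products preserve short exact sequences of proper $G$-algebras. So, for
$P=M^{\otimes i}$, the class $\eta$ maps $\K_*((C_0(O_j)\otimes P)\rtimes_rG)$ into the
image of $\K_*((C_0(O_{j-1})\otimes P\otimes M)\rtimes_rG)$. Since $O_k=Z$ and
$O_0=\emptyset$, applying $\eta$ a total of $k$ times gives zero.
\end{proof}

\subsection{A Chern--Weil formula.}
On the algebra $R_X$ an invariant functional can be paired with K-theory.

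\begin{lemma}\label{lem:CW}
Let $\lambda$ be an invariant functional which restricts to a measure $\mu$ on $U$. There
are a homomorphism $\mathrm{ch}_\lambda:\K_0(R_X)\to\mathbb{C}$ and a constant
$\kappa\neq0$ with the following property. If $y\in\K_0(R_U)$ and
$\iota_*(y)=\beta\times x$ with $x\in\K_0(I_U)$, then $\mathrm{ch}_\lambda$ takes the value
$\kappa\,\tau_\mu(x)$ on the image of $y$.
\end{lemma}

\begin{proof}
Summing over the fibres of $p:W^k\to X$ and then applying $\lambda$ gives an invariant
functional for $\Gh$. Let $\nu$ be the associated trace on $\mathbb{C}[\Gh]$.

Let $\mathcal{R}_X\subseteq R_X$ consist of the compactly supported functions $f$ which take
values in a finite-dimensional subspace of $\mathbb{C}[\Gh]$, are smooth on each face of
$L$, and satisfy $f(t)\in\mathbb{C}[\Gh^{J(t)}]$. We have $J(t')\subseteq J(t)$ for $t'$
near $t$, so a smooth partition of unity shows that $\mathcal{R}_X$ is dense. On each face,
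$f$ takes values in one finite-dimensional $*$-algebra. Hence $\mathcal{R}_X$ and its matrix
algebras are closed under holomorphic functional calculus, and
$\K_0(\mathcal{R}_X)=\K_0(R_X)$. The same applies to the algebra $\mathcal{R}_U$ defined
using $U$.

Orient $L$ as the boundary of $[0,1)^k$. The boundary terms of adjacent faces cancel in
Stokes' theorem, so $\int_L\nu(f_0\,df_1\cdots df_{2m})$ is a cyclic cocycle on
$\mathcal{R}_X$. Its pairing with $\K_0$ \cite[Chapter~III]{Co} is the homomorphism
\begin{equation}\label{eq:ch}
\mathrm{ch}_\lambda([e])=\int_L(\Tr\otimes\nu)\big(e\,(de)^{2m}\big).
\end{equation}

Now write $y=[e]-[e_0]$, where $e$ is a projection over the unitization of $\mathcal{R}_U$
and $e_0$ is its scalar part. The entries of $e-e_0$ take values in a corner $D=1_KB_U1_K$,
with $K\subseteq p^{-1}(U)$ compact and open. On $B_U$ the functional $\nu$ gives a positive
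trace which extends $\tau_\mu$, and this trace is bounded on $D$. So \eqref{eq:ch}, applied
to compactly supported $D$-valued functions which are smooth on each face, also defines a
homomorphism on $\K_0(C_0(L,D))$. Its value on $\beta\times[q]$ is
$\kappa\,(\Tr\otimes\nu)(q)$, where $\kappa=\int_L\Tr(b\,(db)^{2m})\ne0$ for a Bott
projection $b$. By Bott periodicity these classes generate $\K_0(C_0(L,D))$, and the result
follows.
\end{proof}

\begin{theorem}\label{thm:index}
Let $U\subseteq X$ be an open invariant set for which \eqref{eq:exact} is exact. Let $\mu$
be a measure on $U$ which is the restriction of an invariant functional on $X$. Then
$\tau_\mu(\partial u)=0$ for every $u\in\K_1(\Cr(G|_{X\setminus U}))$ in the range of the
Baum--Connes assembly map.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:lift} there are $k$ and $v\in\K_1(R_Y)$ with $\iota_*(v)=\beta\times u$.
Let $y\in\K_0(R_U)$ be the index of $v$. By naturality, $\iota_*(y)=\pm\beta\times\partial u$.
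By exactness, $y$ maps to zero in $\K_0(R_X)$. Lemma~\ref{lem:CW} now gives
$\tau_\mu(\partial u)=0$.
\end{proof}

\section{Stable finiteness}\label{sec:sf}

The index theorem shows that the measures of Section~\ref{sec:levels} rule out infinite
projections. Amenability plays no role here.

\begin{theorem}\label{thm:sf}
Let $G$ be an ample groupoid, and consider the two conditions
\begin{enumerate}[(i)]
\item $\Cr(G)$ is stably finite;
\item $G$ satisfies the coboundary condition.
\end{enumerate}
Condition~(i) implies~(ii). Suppose that $G$ is inner exact, and that the assembly map for
$G|_Y$ is surjective onto $\K_1(\Cr(G|_Y))$ for every closed invariant $Y\subseteq X$. Then
the two conditions are equivalent.
\end{theorem}

\begin{proof}
$(i)\Rightarrow(ii)$: This is observed in~\cite{RS}. A non-zero positive element of $H_G$
gives a non-zero projection over $\Cr(G)$ with zero class in $\K_0$, and this contradicts
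stable finiteness.

$(ii)\Rightarrow(i)$: Suppose that $v\in M_n(\Cr(G)^+)$ is a non-unitary isometry. Then
$e=1-vv^*$ is a non-zero projection in $M_n(\Cr(G))$ with zero class in $\K_0$. Let $O$ be
the non-empty open set on which $\Tr\mathbb{E}(e)>0$. Take $\mathcal{U}$ from
Proposition~\ref{prop:chain}, and let $U$ be its smallest member containing $O$. By inner
exactness, $e\in M_n(I_U)$.

A projection in the closure of an increasing union of ideals lies in one of them. So $U$ is
not the union of smaller members of $\mathcal{U}$, and there is a jump $(U^-,U)$. Let $\mu$
be its measure. Since $O\not\subseteq U^-$, we have $\tau_\mu([e])>0$. On the other hand,
$[e]\in\K_0(I_U)$ vanishes in $\K_0(\Cr(G))$, so it lies in the range of $\partial$. This
contradicts Theorem~\ref{thm:index}.
\end{proof}

\begin{remark}
For minimal groupoids, complete non-paradoxicality is a further equivalent
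condition~\cite{RS}. This fails in general. For the shift on $\Z\cup\{\pm\infty\}$, every
non-empty compact open set has finite non-zero measure for some invariant measure, and yet
$1_{\{0\}}$ is a coboundary.
\end{remark}

\section{Quasidiagonality}\label{sec:qd}

In this section and the next, until Theorem~\ref{thm:main}, $G$ is amenable and satisfies
the coboundary condition. Put $A_0=\Cr(G)$ and $A=A_0^+$, and let
$\C=\{I_U:U\in\mathcal{U}\}$. By Proposition~\ref{prop:chain} and inner exactness, $\C$ is a
chain of ideals from $0$ to $A_0$ which is closed under intersections and under closures of
unions. For $I\in\C$ the algebra $A/I$ is nuclear and satisfies the UCT. We write
$q_I:A\to A/I$ for the quotient map. All representations are unital.

Fix a dense sequence $(u_n)$ in the unitary group of $A$, and let
$F=\{u_n/n,\ u_n^*/n:n\ge1\}$. This set is self-adjoint and relatively compact, its span is
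dense, and $a^*a$ is a scalar in $(0,1]$ for each $a\in F$. For a map $\phi$ on $A$ we put
$\|\phi\|_F=\sup_{a\in F}\|\phi(a)\|$.

\subsection{Jumps.}
At a jump, the index theorem lets us compare the two quotients up to a perturbation in an
AF algebra. This is the only further use that we make of the measures.

\begin{lemma}\label{lem:core}
Let $(I^-,I)$ be a jump of $\C$. There are a unital AF algebra $D$, an essential
representation $\rho$ of $A$ with kernel $I$ on a separable Hilbert space $\Hs$, and a unital
$*$-homomorphism $\pi:A\to M(D\otimes\mathbb{K}(\Hs))$ with kernel $I^-$, such that
\[
d(a):=\pi(a)-1\otimes\rho(a)\in D\otimes\mathbb{K}(\Hs)\qquad\text{for all }a\in A.
\]
\end{lemma}

\begin{proof}
Let $(U^-,U)$ be the corresponding jump of $\mathcal{U}$, with measure $\mu$. The trace
$\tau_\mu$ is faithful on $B=I/I^-=\Cr(G|_{U\setminus U^-})$. Partition $U\setminus U^-$
into relatively open compact sets $K_n$. Choose non-zero projections $e_n\in\mathcal{Q}$
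with $\sum_n\mu(K_n)\,\mathrm{tr}(e_n)<1$, and let $e=\sum_n1_{K_n}\otimes e_n$, a multiplier
of $B\otimes\mathcal{Q}$.

The corner $B_1=e(B\otimes\mathcal{Q})e$ is full, and $\tau_\mu\otimes\mathrm{tr}$ extends
from $B_1$ to a faithful tracial state on $B_1^+$. By Theorems~\ref{thm:Tu}
and~\ref{thm:Sch}, $B_1^+$ embeds in a simple unital AF algebra, preserving the trace. By
Elliott's classification of AF algebras, we may follow this with a trace-preserving
embedding into a simple unital AF algebra $D$ whose trace identifies $\K_0(D)$ with a
rational subspace of $\mathbb{R}$.

The ideal $I$ acts non-degenerately, by compact operators and with kernel $I^-$, on the
Hilbert $D$-module $(B\otimes\mathcal{Q})e\otimes_{B_1}D$. The induced map
$\K_0(I)\to\K_0(D)\subseteq\mathbb{R}$ is $\tau_\mu$. Extend the action to $A_0$ and apply
Kasparov's stabilization theorem. This gives $\pi_0:A_0\to M(D\otimes\mathbb{K})$ with
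$\pi_0(I)\subseteq D\otimes\mathbb{K}$ and $I\cap\ker\pi_0=I^-$.

The resulting extension of $A_0/I$ by $D\otimes\mathbb{K}$ has index map
$\tau_\mu\circ\partial$, which is zero by Theorems~\ref{thm:Tu} and~\ref{thm:index}. Since
$\K_1(D)=0$ and $\K_0(D)$ is divisible, the UCT shows that its class in $\KK^1(A_0/I,D)$ is
zero. Let $\rho$ be a faithful essential representation of $A/I$. By
Theorem~\ref{thm:abs}(i), a unitary conjugate of $\pi_0\oplus(1\otimes\rho)$ agrees with
$1\otimes\rho$ on $A_0$ modulo $D\otimes\mathbb{K}$. Let $\pi$ be its unitization. Its
kernel lies in $I$ because $\rho$ is essential, so the kernel is $I^-$.
\end{proof}

\subsection{Nearby quotients.}
Away from jumps, nuclearity makes the quotients vary continuously.

\begin{lemma}\label{lem:inverse}
Let $\pi$ be a representation of $A$ with kernel $I$. Let $(\phi_\alpha)$ be a net of ucp
maps from $A$ to \cstar-subalgebras $B_\alpha\subseteq\mathbb{B}(\Hs_\pi)$, each with its own
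unit, which converges to $\pi$ in the point-strong topology. Given $\delta>0$, for all large
$\alpha$ there is a ucp map $\Theta:B_\alpha\to A/I$ with
$\|\Theta\phi_\alpha-q_I\|_F<\delta$.
\end{lemma}

\begin{proof}
Approximately factor the identity of $A/I$ through ucp maps $A/I\to M_r\to A/I$. By Arveson's
extension theorem and \cite[Corollary~1.6.3]{BO}, we may take the first of these to be
$\theta\circ\pi$ with $\theta:\mathbb{B}(\Hs_\pi)\to M_r$ normal and ucp. Then
$\theta\phi_\alpha\to\theta\pi$ pointwise in norm. In particular
$\theta(1_{B_\alpha})\to1$, so a small correction makes $\theta|_{B_\alpha}$ unital.
\end{proof}

By an \emph{interval about} $I_c\in\C$ we mean an interval of $\C$ which is a neighbourhood
of $I_c$ in the order topology.

\begin{lemma}\label{lem:near}
For $I_c\in\C$ and $\delta>0$ there is an interval $N$ about $I_c$ such that, for all
$I,I'\in N$, some ucp map $\theta:A/I\to A/I'$ satisfies $\|\theta q_I-q_{I'}\|_F<\delta$.
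\end{lemma}

\begin{proof}
Suppose that $I_c$ is the closure of the union of the smaller members of $\C$. The
Choi--Effros theorem gives a ucp lifting $A/I_c\to A$. Composing it with $q_{I_-}$, for a
large enough $I_-\subsetneq I_c$, gives a map $A/I_c\to A/I_-$ with error less than
$\delta/2$.

Suppose that $I_c$ is the intersection of the larger members. Take the direct sum of one
representation with kernel $I$ for each $I\supsetneq I_c$, and apply
Lemma~\ref{lem:inverse} to the finite partial sums. This gives $I_+\supsetneq I_c$ and a map
$A/I_+\to A/I_c$ with error less than $\delta/2$.

In the remaining cases put $I_-=I_c$ or $I_+=I_c$ respectively. Let $N=[I_-,I_+]$, and take
for $\theta$ the composite $A/I\to A/I_+\to A/I_c\to A/I_-\to A/I'$.
\end{proof}

\begin{lemma}\label{lem:finite}
Suppose that an interval is given about each member of $\C$. Then there is a finite chain
$A_0=I_0\supsetneq I_1\supsetneq\dots\supsetneq I_r=0$ in $\C$ such that each pair
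$(I_{i+1},I_i)$ is a jump or lies in one of the given intervals.
\end{lemma}

\begin{proof}
Let $I_c$ be the infimum of the ideals that can be reached from $A_0$ by such steps. The
interval about $I_c$ contains one of these ideals, so $I_c$ can be reached. If $I_c\ne0$,
then either $I_c$ is the top of a jump or its interval contains a smaller ideal. Both are
impossible.
\end{proof}

\subsection{Caps.}
The length of the chain in Lemma~\ref{lem:finite} is not under our control. We therefore
need a property which passes along the chain with no loss in the constant. From now on,
Hilbert spaces are separable.

\begin{definition}
A representation $\pi$ of $A$ on $\Hs$ is \emph{$\eps$-capped} if there are representations
$\sigma_n$ of $A$ on spaces $\Hs_n$, and finite-rank projections $P_n$ on $\Hs\oplus\Hs_n$,
such that $P_n\xi\to\xi$ for all $\xi\in\Hs$ and
$\limsup_n\|[P_n,\pi\oplus\sigma_n]\|_F\le\eps$.
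\end{definition}

By a diagonal argument, it is enough to arrange this separately for each finite-dimensional
subspace of a dense subspace of $\Hs$, and for each constant larger than $\eps$. In
particular, countable direct sums of $\eps$-capped representations are $\eps$-capped.

\begin{lemma}\label{lem:noloss}
Suppose that $\rho$ is $\eps$-capped, and that $w:\Hs_\pi\to\Hs_\rho$ is an isometry with
$\|\rho(a)w-w\pi(a)\|\le\eps/4$ for all $a\in F$. Then $\pi$ is $\eps$-capped.
\end{lemma}

\begin{proof}
Let $V\subseteq\Hs_\pi$ be finite-dimensional. Using a quasicentral approximate unit, choose
a finite-rank positive contraction $e$ with $e|_V=1$ such that $c=e^{1/2}$ and
$s=(1-e)^{1/2}$ commute with $\pi(F)$ to within $\eps/8$. Define an isometry
$v:\Hs_\rho\to\Hs_\pi\oplus\Hs_\rho$ by
\[
v\xi=\big(cw^*\xi,\ \xi-w(1-s)w^*\xi\big).
\]
Its range contains $V\oplus0$. For $a\in F$, the operator
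$D_a=(\pi\oplus\rho)(a)v-v\rho(a)$ has finite rank. Its two components have norms at most
$3\eps/8$ and $5\eps/8$, so $\|D_a\|\le\eps$.

Let $\sigma_n$ and $P_n$ be as in the definition for $\rho$. Put $v_n=v\oplus1_{\Hs_n}$ and
$Q_n=v_nP_nv_n^*$. Then $Q_n\to1$ on $V$. Write
\[
S_n=(1-P_n)(\rho\oplus\sigma_n)(a)P_n,\qquad T=(1-vv^*)D_a.
\]
We have $1-Q_n=(1-v_nv_n^*)+v_n(1-P_n)v_n^*$, and $D_a$ is compact. Therefore
\[
(1-Q_n)(\pi\oplus\rho\oplus\sigma_n)(a)\,v_nP_n=v_nS_n+T+o(1)
\]
in norm. The operators $v_nS_n$ and $T$ have orthogonal ranges. Also $\|S_nT^*\|\to0$,
because $S_n\to0$ strongly on $\Hs_\rho$ and $T$ is compact. So the norm of the right-hand
side is at most $\max(\|S_n\|,\|T\|)+o(1)$, which is at most $\eps+o(1)$. These estimates are
uniform on the relatively compact set $F$. Since $F=F^*$, we conclude that
$\limsup_n\|[Q_n,\pi\oplus\rho\oplus\sigma_n]\|_F\le\eps$.
\end{proof}

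\begin{proposition}\label{prop:qd}
For every $I\in\C$, the algebra $A/I$ is quasidiagonal.
\end{proposition}

\begin{proof}
We give the proof for $I=0$. The general case is the same, with $A/I$ in place of $A$ and
the part of $\C$ above $I$ in place of $\C$.

Fix $\eps>0$. Apply Lemma~\ref{lem:near} with $\delta=\eps^2/32$, and then
Lemma~\ref{lem:finite}. We show by induction on $i$ that every representation of $A$ which
factors through $A/I_i$ is $\eps$-capped. This is clear for $A/I_0=\mathbb{C}$.

Suppose first that $I_i$ and $I_{i+1}$ lie in a common interval, and let
$\theta:A/I_i\to A/I_{i+1}$ be as in Lemma~\ref{lem:near}. For a representation $\pi$ of
$A/I_{i+1}$, Stinespring's theorem gives $\pi\theta=w^*\rho(\cdot)w$ with $\rho$ a
representation of $A/I_i$. Since $a^*a$ is a scalar for $a\in F$, expanding the square gives
$\|\rho(a)w-w\pi(a)\|^2\le2\delta$. So Lemma~\ref{lem:noloss} applies.

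Now suppose that $(I_{i+1},I_i)$ is a jump, and take $D$, $\rho$, $\pi$ and $d$ from
Lemma~\ref{lem:core}. Represent $D$ faithfully on a space $\mathcal{L}$, so that $\pi$ acts
on $\mathcal{L}\otimes\Hs$. Let $V\subseteq\mathcal{L}$ be finite-dimensional. For a
finite-dimensional unital subalgebra $D'\subseteq D$, let $Q$ be the projection onto $D'V$.
By choosing $D'$ large, we can make $\|[Q\otimes1,d]\|_F$ as small as we wish. By induction
$\rho$ is $\eps$-capped, say by $\sigma_n$ and $P_n$. Since $\|[1\otimes P_n,d]\|_F\to0$, we
have
\[
\limsup_n\big\|[Q\otimes P_n,\ \pi\oplus(1\otimes\sigma_n)]\big\|_F
\le\eps+\|[Q\otimes1,d]\|_F.
\]
Hence $\pi$ is $\eps$-capped, and so is its infinite multiple. This is a faithful essential
representation of $A/I_{i+1}$. By Voiculescu's theorem and Lemma~\ref{lem:noloss}, every
representation of $A/I_{i+1}$ is $\eps$-capped.

Thus a faithful representation of $A$ is $\eps$-capped for every $\eps>0$. Compressing by
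the resulting projections gives ucp maps from $A$ to matrix algebras which are
asymptotically multiplicative and asymptotically isometric.
\end{proof}

\section{AF embeddings}\label{sec:af}

To pass from quasidiagonality to an AF embedding, we need finite families of approximate
representations such that each member of one family is nearly a direct sum of members of
the family before it.

\subsection{Models.}
For $I\in\C$, a \emph{model of $A/I$} is a ucp map $\phi:A\to M_k$ which vanishes on $I$.
We allow $k=0$. Its \emph{defect} is
\[
\df(\phi)=\sup_{a\in F}\|\phi(a^*a)-\phi(a)^*\phi(a)\|^{1/2},
\]
and $\phi$ is a \emph{$\delta$-model} if $\df(\phi)<\delta$. Models whose defects tend to
zero are asymptotically multiplicative. Since $a^*a$ is a scalar for $a\in F$, we have
\begin{equation}\label{eq:def}
|\df(\phi)^2-\df(\psi)^2|\le2\|\phi-\psi\|_F.
\end{equation}
A model $\phi$ of $A/I$ is \emph{$\delta$-faithful} if $\|\Theta\phi-q_I\|_F<\delta$ for some
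ucp map $\Theta:M_k\to A/I$. By Proposition~\ref{prop:qd} and Lemma~\ref{lem:inverse}, $A/I$
has $\delta$-faithful $\delta$-models for every $\delta>0$.

We write direct sums of models additively. We write $\phi\sim_\eps\psi$ if there are
$k\ge1$ and a unitary $v$ with $\|\mathrm{Ad}(v)\circ k\phi-k\psi\|_F<\eps$. Errors add when
such relations are composed. When we take direct sums of such relations, the error is the
\emph{maximum} of the errors.

\begin{lemma}\label{lem:split}
Let $\psi$ and $\sigma$ be $\delta$-models of $A/I$, where $\delta<1$ and $\sigma$ is
$\delta$-faithful. Then $m\sigma\sim_{3\sqrt\delta}\psi+\psi^c$ for some $m$ and some
$3\sqrt\delta$-model $\psi^c$ of $A/I$.
\end{lemma}

\begin{proof}
Take $\Theta$ for $\sigma$. The map $\psi\Theta$ between matrix algebras is a compression of
a multiple of the identity representation. So $\psi'=\psi\Theta\sigma$ is the compression of
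some $m\sigma$ by a projection $P$, and $\|\psi'-\psi\|_F<\delta$. By~\eqref{eq:def},
\[
\|(1-P)(m\sigma)(a)P\|^2\le\df(\psi')^2<3\delta\qquad(a\in F).
\]
Let $\psi^c$ be the compression of $m\sigma$ by $1-P$. Then
$\df(\psi^c)^2<\delta^2+3\delta$, and $m\sigma$ is within $\sqrt{3\delta}+\delta$ of
$\psi+\psi^c$.
\end{proof}

Let $\mathcal{P}$ be a finite set of projections over $A/I$. A model of $A/I$ with small
enough defect sends each of them to a matrix which is close to a projection. The ranks of
these projections form a \emph{rank vector} in $\Z^{\mathcal{P}}$, which is additive under
direct sums.

\begin{lemma}\label{lem:unique}
For $I\in\C$ and $\eta>0$ there are $\delta>0$ and a finite set $\mathcal{P}\ni1$ of
projections over $A/I$ with the following property. If $\zeta$ and $\zeta'$ are
$\delta$-models of $A/I$ with the same rank vector, then $\zeta+\psi\sim_\eta\zeta'+\psi$
for some $\eta$-model $\psi$ of $A/I$.
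\end{lemma}

\begin{proof}
If not, there are counterexamples $\zeta_n,\zeta_n':A/I\to M_{k_n}$ with defects tending to
zero, whose ranks eventually agree on each projection in a set that generates $\K_0(A/I)$.
They define unital $*$-homomorphisms $\phi$ and $\phi'$ from $A/I$ to
$D=\prod_n(M_{k_n}\otimes\mathcal{Q})/\bigoplus_n(M_{k_n}\otimes\mathcal{Q})$ which agree on
$\K_0$. As $\K_1(D)=0$ and $\K_0(D)$ is divisible, the UCT gives $[\phi]=[\phi']$ in
$\KK(A_0/I,D)$.

Let $\rho$ be a faithful essential representation of $A/I$. By Theorem~\ref{thm:abs}(ii),
some unitary $v\in1+D\otimes\mathbb{K}$ conjugates $\phi\oplus(1\otimes\rho)$ to within
$\eta/2$ of $\phi'\oplus(1\otimes\rho)$ on $F$. By Proposition~\ref{prop:qd}, there are
finite-rank projections $P$ which increase to $1$ and asymptotically commute with $\rho$.
For large $P$, the map $\psi=P\rho(\cdot)P$ is an $\eta$-model, and the compression of $v$ is
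close to a unitary. This unitary conjugates $\phi\oplus(1\otimes\psi)$ to within $3\eta/4$ of
$\phi'\oplus(1\otimes\psi)$. Lift it to a sequence of unitaries, and approximate each of
them using a matrix subalgebra of $\mathcal{Q}$. We obtain
$\zeta_n+k_n\psi\sim_\eta\zeta_n'+k_n\psi$ for large $n$, a contradiction.
\end{proof}

It follows that good models are generated, after stabilization, by finitely many models.

\begin{lemma}\label{lem:fg}
For $I_c\in\C$ and $\eps>0$ there are an interval $N$ about $I_c$ and $\delta_1>0$ with the
following property. For each $I\in N$ and each $\delta_1$-faithful $\delta_1$-model $\sigma$
of $A/I$, there is a finite set $\Omega$ of $\eps$-models of $A/I$ such that every
$\delta_1$-model $\zeta$ of any $A/I'$ with $I'\in N$ satisfies
\[
\zeta+m\sigma\sim_\eps\text{a sum of members of }\Omega\qquad\text{for some }m.
\]
\end{lemma}

\begin{proof}
Choose $\eta<1/4$ such that $\eta'=2\sqrt\eta$ satisfies $6\sqrt{\eta'}+4\eta<\eps$. Take
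$\delta\le\eta$ and $\mathcal{P}$ from Lemma~\ref{lem:unique} for $I_c$ and $\eta$. Choose
$\delta_1$ with $\delta_1^2+2\delta_1<\delta^2$, and take $N$ from Lemma~\ref{lem:near} for
$\delta_1$. The rank vectors of the $\delta$-models of $A/I_c$ generate a subgroup of
$\Z^{\mathcal{P}}$. This subgroup is generated by the rank vectors of finitely many of these
models, say $\omega_1,\dots,\omega_s$.

By Lemma~\ref{lem:near} and~\eqref{eq:def}, $\zeta$ is within $\delta_1$ of a $\delta$-model
$\zeta_c$ of $A/I_c$. There are sums $\chi$ and $\chi'$ of the $\omega_j$ such that
$\zeta_c+\chi$ and $\chi'$ have the same rank vector. So
$\zeta+\chi+\psi\sim_{2\eta}\chi'+\psi$ for an $\eta$-model $\psi$ of $A/I_c$. Now compose
$\psi$ and each $\omega_j$ with the map $A/I\to A/I_c$ of Lemma~\ref{lem:near}, keeping the
same names. They become $\eta'$-models of $A/I$, and the relation holds with error $4\eta$.

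Lemma~\ref{lem:split} gives complements $\omega_j^c$ and $\psi^c$ in multiples of $\sigma$.
Let $\chi^c$ be the sum of the $\omega_j^c$ that corresponds to $\chi$. For suitable $m$ and
$m'$,
\[
\zeta+m\sigma\sim\zeta+\chi+\chi^c+\psi+\psi^c\sim\chi'+\chi^c+\psi+\psi^c
\sim\chi'+\chi^c+m'\sigma,
\]
with errors $3\sqrt{\eta'}$, $4\eta$ and $3\sqrt{\eta'}$. Let $\Omega$ consist of $\sigma$,
the $\omega_j$ and the $\omega_j^c$.
\end{proof}

Each jump $(I^-,I)$ has a distinguished family of models. Fix $D$, $\rho$, $\pi$ and $d$ as
in Lemma~\ref{lem:core}. Write $D$ as the closure of an increasing union of
finite-dimensional unital subalgebras $D_l$, with conditional expectations $E_l:D\to D_l$.
Choose finite-rank projections $P_l$ which increase to $1$ and asymptotically commute with
$\rho$. For a finite-dimensional representation $\nu$ of $D_l$, put
\[
\sigma_l^\nu(a)=(\nu E_l\otimes\mathrm{id})\big((1\otimes P_l)\pi(a)(1\otimes P_l)\big).
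\]
We write $\sigma_l$ for this model when $\nu$ contains each irreducible representation
exactly once.

\begin{lemma}\label{lem:coremodels}
Let $\delta>0$. The following statements hold for all large $l$.
\begin{enumerate}[(i)]
\item Each $\sigma_l^\nu$ is a $\delta$-model of $A/I^-$, and $\sigma_l$ is
$\delta$-faithful.
\item If $l'\ge l$ and $\nu$ is a representation of $D_{l'}$, then
$\sigma_{l'}^\nu\sim_\delta\sigma_l^{\nu|_{D_l}}+\zeta$ for some $\delta$-model $\zeta$ of
$A/I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Before $\nu$ is applied, the model takes $a$ to $1\otimes P_l\rho(a)P_l+d_l(a)$, where
$\|d_l-d\|_F\to0$. These maps are asymptotically multiplicative. They converge strongly to
$\pi$ when $D$ is faithfully represented. So (i) follows from Lemma~\ref{lem:inverse}.
For~(ii), let $\zeta$ be the sum of $\dim\nu$ copies of the compression of $\rho$ by
$P_{l'}-P_l$.
\end{proof}

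\subsection{Admissible classes.}
Let $\mathcal{M}$ be a class of models of $A$ which is closed under direct sums. For
$I\in\C$, let $\mathcal{M}_I$ consist of the models $\zeta$ with the following property: for
every $\gamma>0$ there are $k\ge1$ and a $\gamma$-model $\chi$ of $A/I$ with
$k\zeta+\chi\in\mathcal{M}$. Note that $\mathcal{M}_{I'}\subseteq\mathcal{M}_I$ when
$I\subseteq I'$.

\begin{definition}
The class $\mathcal{M}$ is \emph{admissible}, with constant $\delta_0>0$, if the following
conditions hold.
\begin{enumerate}
\item[(A1)] For each $I\in\C$, every $\delta_0$-model of $A/I$ lies in $\mathcal{M}_I$.
\item[(A2)] For each jump $(I^-,I)$ and all large $l$, every $\sigma_l^\nu$ lies in
$\mathcal{M}_I$. Moreover, for every $\delta_0$-model $\zeta$ of $A/I^-$ there is an $m$ with
$\zeta+m\sigma_l\in\mathcal{M}_I$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:step}
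Let $\mathcal{M}$ be admissible with constant $\delta_0$, and let
$0<\eps<\min(\delta_0,1)$. There is a finite set $\mathcal{T}\subseteq\mathcal{M}$ of
$\eps$-models, one of which is an $\eps$-faithful model of $A$, such that the class
\[
\mathcal{M}'=\{\phi: k\phi\sim_{2\eps}\text{a sum of members of }\mathcal{T}
\text{ for some }k\ge1\}
\]
is admissible.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:finite} to the intervals of Lemma~\ref{lem:fg} to obtain
$I_0\supsetneq\dots\supsetneq I_r$. For each $i$, fix one of these intervals which contains
$I_i$, and which also contains $I_{i+1}$ if $i<r$ and $(I_{i+1},I_i)$ is not a jump. Let
$\delta_1\le\eps$ be a constant valid for all of them, and put $\delta=\delta_1^2/16$.

Once $\mathcal{T}$ has been chosen, we call a model \emph{tiled} if some multiple of it is
$\sim_\eps$ a sum of members of $\mathcal{T}$. We call $\zeta$ \emph{$i$-extendable} if
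$k\zeta+\psi$ is tiled for some $k\ge1$ and some $\delta$-model $\psi$ of $A/I_i$. Both
classes are closed under direct sums.

\smallskip
\emph{Step 1: the choice of $\mathcal{T}$.} For each $i$, apply Lemma~\ref{lem:fg} to a
$\delta$-faithful $\delta$-model of $A/I_i$. By (A1), each $\omega$ in the resulting set
$\Omega$ satisfies $k\omega+\chi\in\mathcal{M}$ for some $k$ and some $\delta$-model $\chi$ of
$A/I_i$. Put these models $k\omega+\chi$ into $\mathcal{T}$. This ensures that
\begin{enumerate}
\item[(a)] every $\delta_1$-model of $A/I_i$ is $i$-extendable, and so is every
$\delta_1$-model of $A/I_{i+1}$ if $(I_{i+1},I_i)$ is not a jump.
\end{enumerate}

For each $i$ such that $(I_{i+1},I_i)$ is a jump, fix $l$ so large that (A2) holds and
Lemma~\ref{lem:coremodels} holds for $\delta$. Apply Lemma~\ref{lem:fg} to the model
$\sigma_l$ of $A/I_{i+1}$, obtaining another set $\Omega$. By (A2), the class
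$\mathcal{M}_{I_i}$ contains $\sigma_l^\nu$ for each irreducible $\nu$, and it contains some
$\omega+m_\omega\sigma_l$ for each $\omega\in\Omega$. For each of these finitely many models,
add a $\delta$-model of $A/I_i$ to a suitable multiple so that the sum lies in $\mathcal{M}$,
and put the sum into $\mathcal{T}$. This ensures that
\begin{enumerate}
\item[(b)] every $\sigma_l^\nu$ is $i$-extendable, and for every $\delta_1$-model $\zeta$ of
$A/I_{i+1}$, some $\zeta+m\sigma_l$ is $i$-extendable.
\end{enumerate}
Finally, use (A1) with $I=0$ to put an $\eps$-faithful $\eps$-model of $A$ into
$\mathcal{T}$.

\smallskip
\emph{Step 2: for $i<r$, for each $\delta$-model $\psi$ of $A/I_{i+1}$ and each $\gamma>0$,
there is a $\gamma$-model $\phi$ of $A/I_{i+1}$ with $\phi\sim_\eps\psi+\zeta$, where $\zeta$
is $i$-extendable.}

If $(I_{i+1},I_i)$ is not a jump, apply Lemma~\ref{lem:split} to a $\delta$-faithful
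$\min(\gamma,\delta)$-model of $A/I_{i+1}$, and use~(a).

If it is a jump, then Lemma~\ref{lem:split} gives $m_1\sigma_l\sim_{3\sqrt\delta}\psi+\psi^c$,
and by~(b) some $\psi^c+m_2\sigma_l$ is $i$-extendable. Choose $l'\ge l$ such that
$\phi=(m_1+m_2)\sigma_{l'}$ is a $\gamma$-model. A faithful representation of $D_{l'}$
contains every irreducible representation of $D_l$. So Lemma~\ref{lem:coremodels}(ii) gives
\[
\phi\sim_\delta(m_1+m_2)\sigma_l+\sigma_l^\nu+\zeta_1
\sim_{3\sqrt\delta}\psi+(\psi^c+m_2\sigma_l)+\sigma_l^\nu+\zeta_1
\]
for some $\nu$ and some $\delta$-model $\zeta_1$ of $A/I_i$. The last three summands are
$i$-extendable, and $\delta+3\sqrt\delta\le\eps$.

\smallskip
\emph{Step 3: for each $i$, each $\delta$-model $\psi$ of $A/I_i$ and each $\gamma>0$, there
is a $\gamma$-model $\chi$ of $A/I_i$ with $\chi\sim_\eps k\psi+\varrho$, where $k\ge1$ and
$\varrho$ is tiled.}

Models of $A/I_0=\mathbb{C}$ have defect zero, so for $i=0$ we can take $\chi=\psi$. Assume
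the claim for $i$, and let $\psi$ be a $\delta$-model of $A/I_{i+1}$. Take $\phi$ and $\zeta$
from Step~2, and suppose that $k\zeta+\psi'$ is tiled, where $\psi'$ is a $\delta$-model of
$A/I_i$. By induction, there is a $\gamma$-model $\chi'$ of $A/I_i$ with
$\chi'\sim_\eps k'\psi'+\varrho'$ and $\varrho'$ tiled. The two errors of size $\eps$ occur in
different direct summands. Therefore
\[
kk'\phi+\chi'\sim_\eps kk'\psi+\big(k'(k\zeta+\psi')+\varrho'\big),
\]
and the model in parentheses is tiled.

\smallskip
\emph{Step 4: $\mathcal{M}'$ is admissible with constant $\delta$.} Suppose that
$\zeta'\sim_\eps\zeta$ and that $k\zeta+\psi$ is tiled, where $\psi$ is a $\delta$-model of
$A/I_i$. Step~3 gives models $\chi\sim_\eps k'\psi+\varrho$ of $A/I_i$ with arbitrarily small
defect. Then $kk'\zeta'+\chi\sim_\eps k'(k\zeta+\psi)+\varrho$, so
$kk'\zeta'+\chi\in\mathcal{M}'$. Thus \emph{any model which is $\sim_\eps$ an $i$-extendable
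model lies in $\mathcal{M}'_{I_i}$}.

By~(a), this gives (A1) for each $I_i$. If $(I_{i+1},I_i)$ is not a jump, it shows that all
$\delta$-models of $A/I_{i+1}$ lie in $\mathcal{M}'_{I_i}$. This gives (A1) for all ideals,
and (A2) for all jumps, between $I_{i+1}$ and $I_i$. If $(I_{i+1},I_i)$ is a jump, then (A2)
for it follows from (a), (b) and Lemma~\ref{lem:coremodels}(ii), for all $l'\ge l$.
\end{proof}

We can now prove our main theorem.

\begin{theorem}\label{thm:main}
For a second countable, Hausdorff, amenable, ample groupoid $G$, the following four
conditions are equivalent.
\begin{enumerate}[(i)]
\item $\Cr(G)$ embeds into an AF algebra.
\item $\Cr(G)$ is quasidiagonal.
\item $\Cr(G)$ is stably finite.
\item $G$ satisfies the coboundary condition.
\end{enumerate}
\end{theorem}

\begin{proof}
The implications $(i)\Rightarrow(ii)\Rightarrow(iii)$ hold for all \cstar-algebras, and
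$(iii)\Rightarrow(iv)$ is part of Theorem~\ref{thm:sf}.

$(iv)\Rightarrow(i)$: The class $\mathcal{M}^0$ of all models is admissible. Apply
Proposition~\ref{prop:step} repeatedly, with constants $\eps_n<2^{-n}$. We obtain admissible
classes $\mathcal{M}^n$ and finite sets $\mathcal{T}_n\subseteq\mathcal{M}^{n-1}$ of
$\eps_n$-models. For $n=1,2,\dots$ in turn, replace the members of $\mathcal{T}_{n+1}$ by
suitable multiples. We may then assume that each of them is within $2\eps_n$, on $F$, of a
unitary conjugate of a sum of members of $\mathcal{T}_n$.

Let $\Phi_n:A\to C_n$ be the direct sum of the members of $\mathcal{T}_n$, where $C_n$ is the
direct sum of their target matrix algebras. There are unital $*$-homomorphisms
$\kappa_n:C_n\to C_{n+1}$ with $\|\kappa_n\Phi_n-\Phi_{n+1}\|_F<2\eps_n$. These errors are
summable, so the $\Phi_n$ converge pointwise to a ucp map $\Phi$ from $A$ to the AF algebra
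$\varinjlim(C_n,\kappa_n)$, and $\|\Phi(a)\|=\lim_n\|\Phi_n(a)\|$. The defects tend to zero,
so $\Phi$ is a $*$-homomorphism. Each $\mathcal{T}_n$ contains an $\eps_n$-faithful model of
$A$, so $\Phi$ is isometric.
\end{proof}

\section{Applications}\label{sec:appl}

We end by translating the coboundary condition for two familiar classes of groupoids.

\subsection{Group actions.}
Let a countable group $\Gamma$ act on a second countable, locally compact, totally
disconnected Hausdorff space $X$. The coboundary subgroup of the transformation groupoid is
\[
H_\Gamma=\big\langle f-t\cdot f: f\in C_c(X,\Z),\ t\in\Gamma\big\rangle.
\]

\begin{corollary}\label{cor:groups}
Let $\Gamma\curvearrowright X$ be as above.
\begin{enumerate}[(i)]
\item Suppose that $\Gamma$ is exact and satisfies the Baum--Connes conjecture with
coefficients. Then $C_0(X)\rtimes_r\Gamma$ is stably finite if and only if
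$H_\Gamma\cap C_c(X,\Z)^+=\{0\}$.
\item Suppose that the action is amenable, for example that $\Gamma$ is amenable. Then
$H_\Gamma\cap C_c(X,\Z)^+=\{0\}$ is equivalent to each of stable finiteness,
quasidiagonality and AF-embeddability of $C_0(X)\rtimes_r\Gamma$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $\Gamma$ is exact, then the transformation groupoid is inner exact. By~\cite{CEO}, the
assembly map for its reduction to a closed invariant set $Y$ is the assembly map for
$\Gamma$ with coefficients in $C_0(Y)$. Now apply Theorems~\ref{thm:sf} and~\ref{thm:main}.
\end{proof}

Part~(i) applies to all hyperbolic groups by Lafforgue's theorem~\cite{La}. For
$\Gamma=\Z^2$, part~(ii) answers Voiculescu's question for totally disconnected spaces.

\subsection{Higher-rank graphs.}
The following corollary removes the cofinality hypothesis from the criterion of Clark, an
Huef and Sims~\cite{CaHS}.

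\begin{corollary}
Let $\Lambda$ be a row-finite $k$-graph with no sources, with coordinate matrices
$A_1,\dots,A_k$. Each of stable finiteness, quasidiagonality and AF-embeddability of
$\cstar(\Lambda)$ is equivalent to
\[
\Big(\sum_{i=1}^k\im(1-A_i^t)\Big)\cap\mathbb{N}\Lambda^0=\{0\}\quad\text{in }\Z\Lambda^0.
\]
\end{corollary}

\begin{proof}
The path groupoid $G_\Lambda$ is amenable and ample, and its \cstar-algebra is
$\cstar(\Lambda)$. By \cite[Proposition~8.2]{RS}, $S(G_\Lambda)$ is the quotient of
$\mathbb{N}\Lambda^0$ by the congruence generated by the relations $x\sim A_i^tx$. Its
Grothendieck group is therefore $\Z\Lambda^0/\sum_i\im(1-A_i^t)$. Since $\Lambda$ has no
sources, only the zero vector represents $0$ in $S(G_\Lambda)$. So the displayed condition
says that no non-zero element of $S(G_\Lambda)$ vanishes in the Grothendieck group. This is
the coboundary condition, and Theorem~\ref{thm:main} applies.
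\end{proof}

\end{document}
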